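\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryA}{Corollary A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\crs}{\operatorname{cr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}

\title{Horospherical foliations without uniform hyperbolicity:\\ uniqueness of quasi-invariant measures and classification on covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
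\maketitle

\begin{abstract}
Let $M$ be a closed manifold that either has nonpositive curvature and rank one, or has no conjugate points and satisfies the visibility axiom. We classify the transverse invariant Radon measures of the horospherical foliation on every cover of $M$ whose injectivity radius is bounded above: the ergodic ones correspond to the extremal conformal measures. On a nilpotent cover they are parametrized by the real homomorphisms of the deck group, and on $M$ there is only one. In particular, the horocycle flow of every closed orientable surface of genus at least two without conjugate points is uniquely ergodic.
\end{abstract}

\section{Introduction and Main Results}

This article is about the invariant measures of the horospherical foliation when the geodesic flow is not uniformly hyperbolic. For closed manifolds of negative curvature and their regular covers these measures have been classified, and the proofs rest on the Anosov property. We show that the classification holds in the two standard larger classes, where horospheres need not be contracted by the flow and no Markov partition is available.

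The uniqueness part adapts the argument of Carrasco and Rodriguez-Hertz \cite{CRH}, which goes back to Marcus \cite{Mar}: weighted averages along the leaves form an equicontinuous family, positivity forces them to converge uniformly to a constant, and this constant determines the quasi-invariant measure. No result of \cite{CRH} is assumed.

Let $M=\Gamma\backslash X$ be a closed connected smooth Riemannian manifold without conjugate points, of dimension at least two, with universal cover $X$. One says that $X$ is a \emph{visibility manifold} if for each $\epsilon>0$ there is $L$ such that a geodesic segment at distance at least $L$ from a point subtends there an angle less than $\epsilon$.

\smallskip
\noindent\textbf{Convention.} Throughout, $M$ is of one of the following types.
\begin{enumerate}
\item[(I)] $M$ has nonpositive curvature and rank one.
\item[(II)] $M$ has no conjugate points and $X$ is a visibility manifold.
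\end{enumerate}
Manifolds of type (I) may contain flats. Type (II) imposes no sign on the curvature, and includes all surfaces of genus at least two without conjugate points \cite{Gr,Eb}.

\smallskip
Fix $o\in X$. For $\xi$ in the visual boundary $\partial X$ let $\beta_\xi(x)=\lim_{z\to\xi}(d(x,z)-d(o,z))$, and put
\[
\HH=\{\beta_\xi+t:\ \xi\in\partial X,\ t\in\R\}\cong\partial X\times\R .
\]
We call $\xi$ the \emph{center} of $u=\beta_\xi+t$. The vectors $-\nabla u(x)$ with $u(x)=0$ form a stable horosphere, and in this way $\HH$ is the space of leaves of the horospherical foliation of $SX$. The group $\Gamma$ acts by $\gamma u=u\circ\gamma^{-1}$, and the geodesic flow by the translations $T_tu=u+t$. For a subgroup $\Delta<\Gamma$, the transverse invariant measures of the foliation over $\Delta\backslash X$ are the same thing as the $\Delta$-invariant Radon measures on $\HH$. Measures are always assumed to be non-zero.

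\begin{definition}
Let $\chi:\Delta\to\R$ be a homomorphism and $s\in\R$. A finite measure $\nu$ on $\partial X$ is \emph{$(\chi,s)$-conformal} for $\Delta$ if
\begin{equation}\label{eq:conf}
\nu(\gamma Z)=\int_Ze^{\chi(\gamma)-s\beta_\xi(\gamma^{-1}o)}\,d\nu(\xi)\qquad(\gamma\in\Delta,\ Z\subset\partial X\text{ Borel}).
\end{equation}
When $\chi=0$ we say \emph{$s$-conformal}. An $s$-conformal measure is \emph{extremal} if it spans an extreme ray of the cone of such measures.
\end{definition}

Condition \eqref{eq:conf} says exactly that the measure $m=d\nu(\xi)\,e^{st}dt$ on $\HH$ satisfies
\begin{equation}\label{eq:qi}
m(\gamma Z)=e^{\chi(\gamma)}m(Z)\qquad(\gamma\in\Delta,\ Z\subset\HH\text{ Borel}).
\end{equation}
The classification problem asks whether all ergodic invariant measures arise in this way. In negative curvature the answer is the following.

\begin{theorem}[\cite{Fu,Mar,BM,BL,Sa04,LS,Led}]\label{thm:known}
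Suppose that $M$ has negative curvature. Then its horospherical foliation is uniquely ergodic. On a regular cover other than $X$, every ergodic transverse invariant measure comes from a conformal measure.
\end{theorem}

Our first result concerns $M$ itself. The measures in it are not assumed to behave in any particular way under the geodesic flow.

\begin{theoremA}
For each homomorphism $\chi:\Gamma\to\R$ there is, up to a constant factor, exactly one Radon measure $m_\chi$ on $\HH$ satisfying \eqref{eq:qi} for all $\gamma\in\Gamma$.
\end{theoremA}

\begin{corollaryA}
The horospherical foliation of $SM$ is uniquely ergodic. In particular, the horocycle flow of any closed orientable surface of genus at least two without conjugate points is uniquely ergodic.
\end{corollaryA}

\paragraph{Covers}
A subgroup $\Delta<\Gamma$ is \emph{confined} if some finite set $P\subset\Gamma\setminus\{1\}$ meets every conjugate of $\Delta$. Equivalently, the injectivity radius of $\Delta\backslash X$ is bounded above. Every non-trivial normal subgroup is confined. The following is the main result of the article.

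\begin{theoremB}
Let $\Delta<\Gamma$ be confined.
\begin{enumerate}
\item[a)] The ergodic $\Delta$-invariant Radon measures on $\HH$ are precisely the measures $d\nu(\xi)\,e^{st}dt$, where $s\in\R$ and $\nu$ is an extremal $s$-conformal measure for $\Delta$.
\item[b)] If $\Delta$ is normal and $\Gamma/\Delta$ is nilpotent, they are precisely the multiples of the measures $m_\chi$ with $\chi|_\Delta=0$.
\end{enumerate}
\end{theoremB}

Some hypothesis on $\Delta$ is needed: for the trivial group the ergodic measures are the Dirac masses.

\paragraph{Comparison with existing literature}
Babillot and Ledrappier \cite{BL} found the measures $m_\chi$ on abelian covers of hyperbolic manifolds; see also \cite{Sch,CRH} for uniqueness with a prescribed Jacobian, and \cite{Bab04} for nilpotent covers. Sarig \cite{Sa04} proved that on abelian covers of closed hyperbolic surfaces there are no others. Regular covers were treated by Ledrappier and Sarig \cite{LS}, and in variable negative curvature by Ledrappier \cite{Led}. In constant curvature, \cite{Sa10,LL} go beyond regular covers, and they also allow cusps, which we do not. As far as we know, Theorem B is new for all infinite covers outside the Anosov setting, and for non-regular covers it is new already in variable negative curvature.

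For the closed manifold, Burniol Clotet proved unique ergodicity on nonpositively curved surfaces \cite{BC1}, and on surfaces without conjugate points whose Green bundles are continuous \cite{BC2}. Corollary A removes the restrictions on the dimension and on the Green bundles. The uniqueness of the conformal measure for type (I) and $\chi=0$ is due to Knieper \cite{Kn}; Coulon \cite{Cou} studies twisted conformal measures for groups with a contracting element.

The closest recent work is that of Choi and Kim \cite{CK}. They classify the invariant measures carried by \emph{recurrent} directions, for groups containing isometries along whose axes geodesics are squeezed together. Corollary A for type (I) and for surfaces should also be within reach of their theorem, and we do not regard those cases as our main contribution. Two things lie outside it. First, we use no squeezing. In higher dimensions, the known results on the geodesic flow of type (II) manifolds assume an entropy gap or a hyperbolic closed geodesic \cite{CKW,Wu}, and we assume neither. Second, the measures of Theorem B are in general carried by rays that escape to infinity in $\Delta\backslash X$.

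Several of our tools are borrowed. The coding rests on the projections of Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}. Changing a ray far from its origin in order to obtain quasi-invariance is the idea behind Sarig's holonomy lemma \cite{Sa04,LS}, and it is also used in \cite{CK}. Lemma \ref{lem:insert} is an extension lemma in the style of \cite{Ya,CGYZ}. The use of cross ratios follows \cite{Bab02}, and the passage from abelian to nilpotent groups follows Margulis \cite{Mrg}. What replaces hyperbolicity, and gives the equicontinuity required by the method of \cite{CRH}, is that the elements of our coding do not expand the uniform distance between Busemann functions (Lemma \ref{lem:nonexp}).

\section{Busemann functions and a coding along contracting axes}\label{sec:coding}

Write $\bar X=X\cup\partial X$ and $|\gamma|=d(o,\gamma o)$. Both types of manifolds have the following properties \cite{EO,Eb}.
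\begin{enumerate}
\item[(B1)] $\bar X$ is compact and $\Gamma$ acts on it by homeomorphisms. Each $x\in X$ is joined to each $z\in\bar X\setminus\{x\}$ by a unique geodesic $[x,z]$, whose initial vector is continuous in $(x,z)$.
\item[(B2)] If $x_n\to\xi\in\partial X$ and $[o,z_n]$ passes within bounded distance of $x_n$, then $z_n\to\xi$.
\end{enumerate}
By (B1), the limit defining $\beta_\xi$ holds in the $C^1$ topology on compact sets. A function $u\in\HH$ decreases at unit speed along the rays to its center, and $\nabla u(o)$ determines the center. We denote by $c_\xi$ the unit speed ray $[o,\xi]$.

An element $g$ is \emph{contracting} if $n\mapsto g^no$ is a quasi-isometric embedding, and the geodesics that avoid some fixed neighborhood of $\langle g\rangle o$ have nearest point projections to $\langle g\rangle o$ of uniformly bounded diameter. Such elements exist: for type (I) by \cite{Bal,BF}, and for type (II) because $X$ is Gromov hyperbolic \cite{Ru}. The commensurator $E$ of $\langle g\rangle$ is virtually cyclic \cite{Ya}. Since $\Gamma$ is torsion-free and not cyclic, $E$ is infinite cyclic, malnormal and of infinite index. We take $g$ to be a generator of $E$. Our statements do not depend on $o$, so we place $o$ on a geodesic translated by $g$. Let $\ell=|g|$, let $g^\pm$ be the ends of this geodesic, and put $b^\pm=\beta_{g^\pm}$.

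\smallskip
\noindent\textbf{Notation.} An \emph{axis} is a coset $Y=\gamma E$, and its ends are $\gamma g^\pm$. For $y\in Y$ we write $y+n=yg^n$. Thus $Y$ is ordered, differences of its points are integers, and $E$ is identified with $\mathbb Z$. For $x\in X$ let $\pi_Y(x)$ be the least $y\in Y$ minimizing $d(x,yo)$, and for $\xi\in\partial X$ let $\pi_Y(\xi)=\limsup_{x\to\xi}\pi_Y(x)\in Y\cup\{\pm\infty\}$. These maps are Borel and equivariant.

\smallskip
There is a constant $C\ge1$ such that, for all $x,x'\in X$ and $z\in\bar X$:
\begin{enumerate}
\item[(G1)] if $y\in Y$ lies between $\pi_Y(x)$ and $\pi_Y(z)$, at distance at least $C$ from both, then $[x,z]$ passes within $C$ of $yo$;
\item[(G2)] if $x'\in[x,z]$, then $\pi_Y(x')$ is within $C$ of the interval between $\pi_Y(x)$ and $\pi_Y(z)$;
\item[(G3)] $|\pi_Y(x)-\pi_Y(x')|\le C(d(x,x')+1)$;
\item[(G4)] if $z_n\to\xi\in\partial X$, then $\pi_Y(z_n)$ is eventually within $C$ of $\pi_Y(\xi)$, or tends to it if it is infinite.
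\end{enumerate}
For segments, (G1)--(G3) are the basic properties of contracting quasi-geodesics \cite{ACT,Si,Ya}, and they pass to rays by (B1). One obtains (G4) by applying (G1) and (G2) to the geodesics issuing from a distant point of $c_\xi$.

The axes, with their nearest point projections, satisfy the projection axioms of \cite{BBF}; see \cite{ACT,Si}. By \cite[Theorem 4.1 and its proof]{BBFS}, the projections between axes can be moved equivariantly by a bounded amount so that the Behrstock inequality becomes an equality. Taking the least element of each modified projection and enlarging $C$, we obtain the following.

\begin{proposition}[\cite{BBF,BBFS}]
There are points $p_Y(Z)\in Y$, defined equivariantly for distinct axes $Y,Z$, such that:
\begin{enumerate}
\item[(P1)] $|\pi_Y(z)-p_Y(Z)|\le C$ if $z$ belongs to $Zo$ or is an end of $Z$;
\item[(P2)] for each $z\in\bar X$, either $|\pi_Y(z)-p_Y(Z)|\le C$ or $|\pi_Z(z)-p_Z(Y)|\le C$;
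\item[(P3)] if $W\ne Z$ and $|p_Z(Y)-p_Z(W)|>C$, then $p_Y(W)=p_Y(Z)$.
\end{enumerate}
\end{proposition}

Call $d(o,Yo)$ the \emph{depth} of $Y$; only finitely many axes have depth below a given bound. Put $\crs_Y(\xi)=\pi_Y(\xi)-\pi_Y(o)$ and
\[
\partial^*=\{\xi\in\partial X:\ \text{for every $T$, infinitely many axes satisfy }\crs_Y(\xi)>T\}.
\]
This is a Borel set, and it is $\Gamma$-invariant by (G3).

\begin{lemma}
There is an equivariant Borel extension $p_Y(\xi)\in Y$ to $\xi\in\partial^*$ such that $|p_Y(\xi)-\pi_Y(\xi)|\le2C$ and (P3) holds with $W=\xi$.
\end{lemma}

\begin{proof}
Choose distinct axes $Z_n$ with $\crs_{Z_n}(\xi)\to+\infty$. By (G1), $Z_no$ contains a point within $C$ of $c_\xi$, and these points tend to $\xi$. So by (P1) and (G4), for every axis $Y$ the sequence $p_Y(Z_n)$ is eventually within $2C$ of $\pi_Y(\xi)$, or tends to it.

Fix $Y$. By (P1) and (G3), $p_{Z_n}(Y)-\pi_{Z_n}(o)$ is bounded in $n$. Hence, for a fixed large $n$ and all large $n'$, we have $p_{Z_n}(Z_{n'})-p_{Z_n}(Y)>C$, and (P3) gives $p_Y(Z_{n'})=p_Y(Z_n)$. Define $p_Y(\xi)$ as this eventual value. Interleaving two sequences shows that it does not depend on the choice of $(Z_n)$, which can be made in a Borel way. Equivariance and (P3) pass to the limit.
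\end{proof}

Fix an integer $N$ that is large compared with all the constants introduced so far; the terms $O(1)$ in this section do not depend on it. Define
\[
\Sigma=\{\xi\in\partial^*:p_E(\xi)>N\},\qquad
S=\{\gamma\in\Gamma\setminus E:\ p_E(\gamma E)>N,\ p_E(\gamma^{-1}E)=-N\}.
\]
Note that $\partial^*=\bigcup_{n\ge0}g^{-n}\Sigma$, and that $S\ne\emptyset$, since any element outside $E$ can be multiplied into $S$ by powers of $g$ on both sides. The set $A$ of \emph{letters} consists of the elements of $S$ that are not products of two elements of $S$. Let $B$ be the closed ball of radius $C$ about $o$.

\begin{lemma}\label{lem:coding}
We have $SS\subset S$ and $S\Sigma\subset\Sigma$. Every element of $S$ is a product of letters, and a product $v$ of $n$ letters has $|v|\ge n$. If $a\in A$ and $n\ge0$, then $g^na\in A$. Finally,
\begin{equation}\label{eq:partition}
\Sigma=\bigsqcup_{a\in A}a\Sigma .
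\end{equation}
\end{lemma}

\begin{proof}
Let $v\in S$, and let $W$ be either a point of $\Sigma$ or an axis $v'E$ with $v'\in S$. Then $p_{vE}(E)=v-N$ and $p_{vE}(vW)>v+N$, so (P3) gives
\begin{equation}\label{eq:first}
p_E(vW)=p_E(vE)>N .
\end{equation}
For $W=v'E$ it also gives $p_{vv'E}(E)=p_{vv'E}(vE)=vv'-N$. This proves the two inclusions.

By (P1) and (G3), $|v|\ge N/C-O(1)\ge2C+1$. By (G1) the segment $[v^{-1}o,v'o]$ meets $B$, so $|vv'|\ge|v|+|v'|-2C\ge\max(|v|,|v'|)+1$. The claims on products follow. If $a\in A$ then $g^na\in S$; and if $g^na=vv'$ with $v,v'\in S$, then \eqref{eq:first} shows that $g^{-n}v\in S$, contrary to $a\in A$.

Given $\xi\in\Sigma$, choose $Y\ne E$ with $p_Y(\xi)-p_Y(E)>2N$, and put $v=p_Y(E)+N$. By (P3), $p_E(Y)=p_E(\xi)$. Thus $v\in S$ and $\xi\in v\Sigma$, and so the sets $a\Sigma$ cover $\Sigma$.

Suppose that $\xi\in a\Sigma\cap a'\Sigma$ with $a\ne a'$. The axes $Y=aE$ and $Y'=a'E$ are distinct, because $a=p_Y(E)+N$. The point $p_Y(Y')$ is at distance greater than $C$ from $p_Y(E)$ or from $p_Y(\xi)$. In the first case, two applications of (P3) give
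\[
p_{Y'}(Y)=p_{Y'}(E)=a'-N,\qquad p_Y(Y')=p_Y(\xi)>a+N,
\]
so $a^{-1}a'\in S$. In the second case they give $p_{Y'}(Y)=p_{Y'}(\xi)$ and then $p_Y(Y')=p_Y(E)$, so $a'^{-1}a\in S$. Neither is possible for letters.
\end{proof}

By \eqref{eq:partition}, each $\xi\in\Sigma$ has a \emph{code} $(x_1,x_2,\dots)\in A^{\mathbb N}$, determined by $\xi\in x_1\cdots x_j\Sigma$ for all $j$. Let $K$ be the closure of $\Sigma\cup\{g^+\}\cup Sg^+$. It is compact, $SK\subset K$, and $\pi_E\ge N-O(1)$ on $K$. For $u,u'\in\HH$ put
\[
\rho(u,u')=\max_B|u-u'|,\qquad\langle u,u'\rangle=\inf_X(u+u').
\]
Since $\nabla u(o)$ determines the center of $u$, $\rho$ is a proper metric inducing the topology of $\HH$. The pairing is $\Gamma$-invariant. Fix a letter $a_0$, and set
\[
w_n=g^na_0\in A,\qquad\kappa(u)=\langle b^-,a_0u\rangle .
\]

\begin{lemma}\label{lem:nonexp}
Let $u,u'\in\HH$ be centered in $K$, and let $v\in S$.
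\begin{enumerate}
\item[a)] $\rho(vu,vu')\le\rho(u,u')$, and $\bigl|\beta_\xi(v^{-1}o)-|v|\bigr|\le2C$ for all $\xi\in K$.
\item[b)] If $u^\pm\in\HH$ have centers $\xi^\pm$ with $\pm\pi_E(\xi^\pm)\ge N/2$, then $\langle u^-,u^+\rangle=\min_B(u^-+u^+)$.
\item[c)] $\rho\bigl(w_nu,\ b^++\kappa(u)+n\ell\bigr)\le\epsilon_n$, where $\epsilon_n\to0$ does not depend on $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\pi_E(x)\le-C$ and that the center $\xi$ of $u$ has $\pi_E(\xi)\ge C$. Then $[x,\xi]$ meets $B$. As $u$ is $1$-Lipschitz and decreases at unit speed along this ray,
\begin{equation}\label{eq:LO}
u(x)=\min_{z\in B}\bigl(d(x,z)+u(z)\bigr).
\end{equation}
This applies to every $x\in v^{-1}B$, which gives a). For b), subtract $d(o,x)$ and let $x\to\xi^-$. We get
\[
\min_B(\beta_{\xi^-}+u^+)=\lim_{x\to\xi^-}\bigl(u^+(x)-d(o,x)\bigr),
\]
and the right side is at most $\beta_{\xi^-}(z)+u^+(z)$ for every $z\in X$.

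For c), note that uniformly in $y,z\in B$,
\[
d(g^{-n}y,z)-n\ell=\bigl(d(y,g^nz)-d(o,g^nz)\bigr)+\bigl(d(g^{-n}o,z)-n\ell\bigr)\longrightarrow b^+(y)+b^-(z).
\]
Now apply \eqref{eq:LO} to the function $a_0u$ at $x=g^{-n}y$, and use b).
\end{proof}

\section{Quasi-invariance under the geodesic flow}\label{sec:flow}

In this section $\Delta$ is a confined subgroup, and $P\subset\Gamma\setminus\{1\}$ is a finite set meeting all its conjugates. Let $\CC$ be the closure in $\{0,1\}^\Gamma$ of the set of conjugates of $\Delta$. It is a compact, totally disconnected, conjugation invariant set of subgroups, each of which meets $P$. The infinitely many conjugates of $E$ intersect trivially in pairs, so we may choose $g$ with $E\cap P=\emptyset$. We also fix $h_1,h_2,h_3\in\Gamma$ such that the axes $h_iE$ are distinct.

\begin{lemma}\label{lem:insert}
There are constants $C_1$ and $R$ with the following property. For every large $T$ and all $\Delta'\in\CC$, $x\in X$ and $\xi\in\partial X$, there are $i$ and $k\in\Delta'\cap h_ig^TPg^{-T}h_i^{-1}$ such that, for $Y=h_iE$,
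\[
|\pi_Y(x)-h_i|\le C_1,\qquad|\pi_Y(k\xi)-(h_i+T)|\le C_1,
\]
and $[x,k\xi]$ passes within $R$ of $o$.
\end{lemma}

\begin{proof}
By (P2) there is $C_0$ such that each $z\in\bar X$ satisfies $|\pi_{h_iE}(z)-h_i|\le C_0$ for at least two values of $i$. Choose $i$ that works for both $x$ and $\xi$. Choose $k_0\in P$ such that $k=h_ig^Tk_0g^{-T}h_i^{-1}$ lies in $\Delta'$. The point $\xi_1=k_0g^{-T}h_i^{-1}\xi$ has $\pi_{k_0E}(\xi_1)$ within $C_0$ of $k_0-T$, which is far from $p_{k_0E}(E)$ when $T$ is large. By (P2), $\pi_E(\xi_1)$ is within $C$ of $p_E(k_0E)$, and so is bounded. Since $k\xi=h_ig^T\xi_1$, this gives the second inequality. The last claim follows from (G1).
\end{proof}

For $v\in S$ put $\tau(v)=\kappa(vb^+)=\langle b^-,a_0vb^+\rangle$.

\begin{lemma}\label{lem:rich}
Let $\Delta'\in\CC$.
\begin{enumerate}
\item[a)] If $O^\pm\subset\bar X$ are open sets meeting $\partial X$, every coset $\Delta'\gamma$ contains an element $k$ with $ko\in O^+$ and $k^{-1}o\in O^-$.
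\item[b)] Every left or right coset of $\Delta'$ meets $S$.
\item[c)] The numbers $\tau(v_2)-\tau(v_1)$, with $v_1,v_2\in S\cap\Delta'$, generate a dense subgroup of $\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) We first show that $\Delta'$ acts minimally on $\partial X$. Given $\xi,\eta\in\partial X$, take $\phi_n\in\Gamma$ with $\phi_no\to\eta$, and apply Lemma \ref{lem:insert} to $\phi_n^{-1}\Delta'\phi_n$, $\phi_n^{-1}o$ and $\phi_n^{-1}\xi$. We obtain $k_n\in\Delta'$ such that $[o,k_n\xi]$ passes within $R$ of $\phi_no$. By (B2), $k_n\xi\to\eta$.

Now take distinct $\gamma_n\in\Delta'\gamma$ with $\gamma_no\to\alpha$ and $\gamma_n^{-1}o\to\omega$. By minimality there are $k'\in\Delta'$ and $k''\in\gamma^{-1}\Delta'\gamma$ with $k'\alpha\in O^+$ and $k''^{-1}\omega\in O^-$. By (B2), $k=k'\gamma_nk''$ works for large $n$.

b) By (G4) there is an open neighborhood $U^+$ of $g^+$ on which $\pi_E>N+C$. Choose an axis $Z$ with $p_E(Z)=-N$, and an open neighborhood $U^-$ of an end of $Z$ on which $|\pi_Z-p_Z(E)|>2C$. By (P2), $\pi_E\le-N+C$ on $U^-$. If $k^{-1}o\in U^-$, then (P1) shows that $k\notin E$, and that either $k^{-1}E=Z$ or $|p_Z(k^{-1}E)-p_Z(E)|>C$. In both cases $p_E(k^{-1}E)=-N$. Hence
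\begin{equation}\label{eq:open}
ko\in U^+,\ k^{-1}o\in U^-\quad\Longrightarrow\quad k\in S .
\end{equation}
So a) gives the claim for right cosets. A left coset of $\Delta'$ is a right coset of a conjugate.

c) Let $\Lambda$ be the closure of the subgroup in question. For $\eta_i\in U^-\cap\partial X$ and $\xi_j\in U^+\cap\partial X$, choose functions $u_i^-,u_j^+\in\HH$ with these centers and consider the cross ratio
\[
[\eta_1,\eta_2,\xi_1,\xi_2]=\langle u_1^-,u_2^+\rangle+\langle u_2^-,u_1^+\rangle-\langle u_1^-,u_1^+\rangle-\langle u_2^-,u_2^+\rangle .
\]
It depends only on the centers, and it is continuous by Lemma \ref{lem:nonexp} b). For $p,q\in S$ we have $\tau(pq)=\langle(a_0p)^{-1}b^-,qb^+\rangle$. So the cross ratio lies in $\Lambda$ whenever $\eta_i=(a_0p_i)^{-1}g^-$ and $\xi_j=q_jg^+$ with $p_i,q_j\in S\cap\Delta'$.

Such quadruples are dense. Indeed, by a) and \eqref{eq:open}, any $\xi\in U^+\cap\partial X$ is a limit of points $q_no$ with $q_n\in S\cap\Delta'$. The ray $[q_n^{-1}o,g^+]$ meets $B$, so $q_ng^+\to\xi$ by (B2). Likewise, any $\eta\in U^-\cap\partial X$ is a limit of points $p_n^{-1}o$ with $p_n\in S\cap\Delta'$. The ray $[p_no,a_0^{-1}g^-]$ meets $B$, so $(a_0p_n)^{-1}g^-\to\eta$. Therefore all values of the cross ratio lie in $\Lambda$.

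There is a geodesic from some $\eta_1\in U^-$ to some $\xi_1\in U^+$: take a limit of rays $[x_n,\xi_1]$ with $x_n\to\eta_1$, all of which meet $B$. Let $x$ be a point on it, and let $\eta_2,\xi_2$ be the ends of a different, nearby geodesic through $x$. Normalize the four functions to vanish at $x$. The triangle inequality gives $\langle u_i^-,u_i^+\rangle=0$. For $i\ne j$, the function $u_i^-+u_j^+$ vanishes at $x$ with non-zero gradient, so $\langle u_i^-,u_j^+\rangle<0$. Thus the cross ratio is negative, and it tends to $0$ as the second geodesic approaches the first. Hence $\Lambda=\R$.
\end{proof}

Next we show that invariant measures live on the coded part of the boundary. No recurrence in $\Delta\backslash X$ is needed.

\begin{proposition}\label{pro:carried}
Every $\Delta$-invariant Radon measure $m$ on $\HH$ is carried by $\partial^*\times\R$.
\end{proposition}

\begin{proof}
Fix $T_0,t_0>0$. Let $Z$ be the set of $u$ with $|u(o)|\le t_0$ whose center $\xi$ satisfies $\crs_Y(\xi)\le T_0$ for all axes of depth greater than $t_0$. Countably many such sets cover the complement of $\partial^*\times\R$, so it suffices to show that $m(Z)=0$. Fix a large $T$ and put $T_1=T-2C_1$. The terms $O(1)$ below depend neither on $T$ nor on $t$.

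Let $t$ be large and let $u\in Z$ have center $\xi$. Choose $\phi\in\Gamma$ with $d(\phi o,c_\xi(t))\le\diam M$, and apply Lemma \ref{lem:insert} to $\phi^{-1}\Delta\phi$, $\phi^{-1}o$ and $\phi^{-1}\xi$. This yields an element $k$ of a finite set depending only on $T$. Making these choices in a Borel way, define
\[
\Theta_tu=u'=\phi k\phi^{-1}u,\qquad\text{where }\phi k\phi^{-1}\in\Delta .
\]
If $\xi'$ is the center of $u'$, the ray $c_{\xi'}$ passes within $R$ of $\phi o$. Hence
\begin{equation}\label{eq:near}
d(c_{\xi'}(t),\phi o)=O(1).
\end{equation}
We draw three conclusions.

\emph{The sets $\Theta_tZ$ lie in a compact set independent of $t$.} We have $u'(o)=t+u'(c_{\xi'}(t))$, $u'(\phi ko)=u(\phi o)$ and $u(o)=t+u(c_\xi(t))$. So $|u'(o)-u(o)|\le|k|+O(1)$.

\emph{There is $L$, independent of $t$, with $m(\Theta_tZ)\ge m(Z)/L$.} By \eqref{eq:near}, $u'$ determines the pair $(\phi,k)$ up to a bounded number of possibilities, and on the set where this pair is constant $\Theta_t$ is an element of $\Delta$.

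\emph{There is $D$ such that $\Theta_tZ\cap\Theta_{t'}Z=\emptyset$ for large $t,t'$ with $|t-t'|>2D$.} The axis $\phi h_iE$ has depth $t+O(1)$ and $\crs_{\phi h_iE}(\xi')\ge T_1$. Suppose that an axis $Y$ of depth in $(t_0,t-D)$ also has $\crs_Y(\xi')\ge T_1$. By (G1), $c_{\xi'}$ passes within $C$ of the orbit point of $\pi_Y(o)+T_1-C$. If $D$ is large compared with $T$, it does so before time $t$. Then (G2) and (G3) give $\pi_Y(c_{\xi'}(t))\ge\pi_Y(o)+T_1-O(1)$. By \eqref{eq:near} and (G3) the same holds for $c_\xi(t)$, and then (G2) gives $\crs_Y(\xi)\ge T_1-O(1)$. For large $T$ this contradicts $u\in Z$. So the least depth beyond $t_0$ of an axis with $\crs_Y(\xi')\ge T_1$ is within $D$ of $t$, which proves the claim.

A compact set thus contains infinitely many disjoint sets of measure at least $m(Z)/L$. Hence $m(Z)=0$.
\end{proof}

\subsection{Exchanging two words}

In the next proposition, either $\zeta=1$, or $\Delta$ is normal and $\zeta\in\Gamma$ is central modulo $\Delta$. In the latter case $\CC=\{\Delta\}$.

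\begin{proposition}\label{pro:exchange}
Let $v_1,v_2:\CC\to S$ be locally constant maps with
\[
v_1(\Delta')\in\Delta',\qquad v_2(\Delta')\in\zeta\Delta',\qquad v_1(\Delta')\ne v_2(\Delta')
\]
for all $\Delta'$. Let $\mathcal T$ be the finite set of values of $\tau(v_2)-\tau(v_1)$. Then every $\Delta$-invariant Radon measure $m$ satisfies
\begin{equation}\label{eq:dom}
m|_{\Sigma\times\R}\le\sum_{r\in\mathcal T}\Bigl((T_{-r}\zeta)_*m+(T_r\zeta^{-1})_*m\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Write each of the finitely many values of $v_1$ and $v_2$ as a word in the letters, and let $b-1$ be the largest number of letters in these words. Take $n$ so large that $w=w_n$ occurs in none of them. For $u\in\Sigma\times\R$ with code $(x_j)$, put
\[
\Delta_j=(x_1\cdots x_j)^{-1}\Delta\,(x_1\cdots x_j)\in\CC .
\]
Call the index $j$ \emph{active}, of type $i$, if $x_j=w$ and the letters that follow spell $v_i(\Delta_j)\,w$. The type is unique.

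\smallskip
\noindent\textbf{Claim.} Almost every $u\in\Sigma\times\R$ has an active index.

\smallskip
By Lemma \ref{lem:rich} b), each $\Delta'\in\CC$ contains an element of the form
\[
k(\Delta')=w\,v_1(w^{-1}\Delta'w)\,w\,v,\qquad v\in S .
\]
The same word serves for all subgroups near $\Delta'$, so by compactness finitely many words suffice. Let $Z$ be a relatively compact Borel set of points without active indices. For $u\in Z$ write $u=pu'$ with $p=x_1\cdots x_j$, and put $\Theta_ju=p\,k(\Delta_j)\,u'$.

The map $\Theta_j$ is injective, and on each set where $p$ is constant it is the element $pk(\Delta_j)p^{-1}$ of $\Delta$. So $m(\Theta_jZ)=m(Z)$. By Lemma \ref{lem:nonexp} a),
\[
\rho(\Theta_ju,u)\le\rho(k(\Delta_j)u',u')\le|k(\Delta_j)|+2C ,
\]
so the sets $\Theta_jZ$ stay in a compact set. The first active index of $\Theta_ju$ lies in $(j-b,j+1]$. Hence infinitely many of these sets are pairwise disjoint, and $m(Z)=0$. This proves the claim.

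\smallskip
Let $Z_i$ be the set of points whose first active index $j$ has type $i$. Write such a point as $u=p\,w\,v_i\,w\,u'$, where $p=x_1\cdots x_{j-1}$ and $v_i=v_i(\Delta_j)$, and define
\[
\Theta u=p\,w\,v_{3-i}\,w\,u' .
\]
The first $j$ letters are unchanged. Whether an earlier index is active depends only on these letters, because $x_j=w$. So $\Theta$ is an involution that exchanges $Z_1$ and $Z_2$. On $Z_1$ it is given piecewise by the elements $(pw)v_2v_1^{-1}(pw)^{-1}\in\zeta\Delta$, and on $Z_2$ by their inverses. Therefore
\begin{equation}\label{eq:push}
\Theta_*(m|_{Z_1})\le\zeta_*m,\qquad\Theta_*(m|_{Z_2})\le\zeta^{-1}_*m .
\end{equation}

Using Lemma \ref{lem:nonexp} c) twice, together with a), we get
\[
\rho\bigl(wv_iwu',\ b^++\tau(v_i)+\kappa(u')+2n\ell\bigr)\le2\epsilon_n .
\]
The prefix $p$ does not expand $\rho$. Hence $\Theta u$ is within $4\epsilon_n$ of $u+r$ on $Z_1$, and of $u-r$ on $Z_2$, where $r=\tau(v_2)-\tau(v_1)\in\mathcal T$.

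Let $\psi\in C_c(\HH)$ be non-negative, and let $\psi_n(u)$ be the supremum of $\psi$ on the $\rho$-ball of radius $4\epsilon_n$ about $u$. Then $\psi(u)\le\sum_r\psi_n(\Theta u-r)$ on $Z_1$, and $\psi(u)\le\sum_r\psi_n(\Theta u+r)$ on $Z_2$. By the claim and \eqref{eq:push}, the integral of $\psi$ against the left side of \eqref{eq:dom} is at most the integral of $\psi_n$ against the right side. Letting $n\to\infty$ finishes the proof.
\end{proof}

\begin{corollary}\label{cor:homog}
Let $m$ be an ergodic $\Delta$-invariant Radon measure. Then $m=d\nu(\xi)\,e^{st}dt$ for some $s\in\R$ and some measure $\nu$ that is $s$-conformal for $\Delta$. If $\Delta$ is normal and $\zeta$ is central modulo $\Delta$, then $\zeta_*m$ is a multiple of $m$.
\end{corollary}

\begin{proof}
By Proposition \ref{pro:carried}, after replacing $(m,\Delta)$ by $(g^n_*m,g^n\Delta g^{-n})$ we may assume that $m(\Sigma\times\R)>0$. All the measures on the right of \eqref{eq:dom} are $\Delta$-invariant and ergodic, so each of them is either proportional to $m$ or singular to it. Consequently $(T_{-r}\zeta)_*m$ is proportional to $m$ for some $r\in\mathcal T$.

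The set $\Lambda$ of those $r$ for which $(T_r)_*m$ is proportional to $m$ is a subgroup of $\R$. It is closed, because $r\mapsto(T_r)_*m$ is vaguely continuous. Suppose that $\Lambda\ne\R$. By Lemma \ref{lem:rich} c), each $\Delta'\in\CC$ contains $v_1,v_2\in S$ with $\tau(v_2)-\tau(v_1)\notin\Lambda$. The same pair serves for nearby subgroups, so the choice can be made locally constant. With $\zeta=1$ this contradicts the previous paragraph. Thus $(T_r)_*m=e^{-sr}m$ for some $s$ and all $r$, and $m$ has the stated form.

Finally, if $\zeta\notin\Delta$ is central modulo $\Delta$, apply the first paragraph to any $v_1\in S\cap\Delta$ and $v_2\in S\cap\zeta\Delta$.
\end{proof}

\section{Uniform convergence of the averages}\label{sec:averages}

We now carry out the averaging argument of \cite{CRH}, with the words of length $n$ playing the role of an expanded piece of leaf. We use the coding of Section \ref{sec:flow} for the confined subgroup $[\Gamma,\Gamma]$.

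Fix a homomorphism $\chi:\Gamma\to\R$ and $s\in\R$, and suppose that $\Gamma$ has a $(\chi,s)$-conformal measure $\nu$. The measure $d\nu\,e^{st}dt$ is invariant under $[\Gamma,\Gamma]$. So, by Proposition \ref{pro:carried}, $\nu$ is carried by $\partial^*=\bigcup_ng^{-n}\Sigma$, and in particular $\nu(\Sigma)>0$. For $\psi\in C(K)$ and $\xi\in K$ define
\[
J(v,\xi)=e^{\chi(v)-s\beta_\xi(v^{-1}o)},\qquad
\LL\psi(\xi)=\sum_{a\in A}J(a,\xi)\,\psi(a\xi).
\]
Since $J$ is a cocycle, $\LL^n$ is given by the same formula with the sum taken over $v\in A^n$. By \eqref{eq:conf} and \eqref{eq:partition},
\begin{equation}\label{eq:eigen}
\int_\Sigma\LL^n\psi\,d\nu=\int_\Sigma\psi\,d\nu .
\end{equation}
By Lemma \ref{lem:nonexp} a), $J(v,\xi)$ is comparable to $e^{\chi(v)-s|v|}$. Taking $\psi=1$ in \eqref{eq:eigen}, we see that the sums converge, and that
\begin{equation}\label{eq:bounded}
\LL^n1(\xi)\asymp\sum_{v\in A^n}e^{\chi(v)-s|v|}\asymp1
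\end{equation}
uniformly in $n$ and $\xi$. Define the averages
\[
R_n\psi=\frac{\LL^n\psi}{\LL^n1}.
\]
These operators depend on $(\chi,s)$ but not on $\nu$.

\begin{proposition}\label{pro:equi}
For every $\psi\in C(K)$, the family $\{R_n\psi\}_n$ is equicontinuous and uniformly bounded.
\end{proposition}

\begin{proof}
Clearly $\|R_n\psi\|_\infty\le\|\psi\|_\infty$. Metrize $K$ by $\delta(\xi,\xi')=\rho(\beta_\xi,\beta_{\xi'})$, and suppose that $\delta(\xi,\xi')\le\eta$. We have $v\beta_\xi=\beta_{v\xi}+\beta_\xi(v^{-1}o)$, and $\rho(v\beta_\xi,v\beta_{\xi'})\le\eta$ by Lemma \ref{lem:nonexp} a). Hence, for all $v\in S$,
\[
|\beta_\xi(v^{-1}o)-\beta_{\xi'}(v^{-1}o)|\le\eta,\qquad\delta(v\xi,v\xi')\le2\eta .
\]
If $\omega$ is the modulus of continuity of $\psi$, it follows that
\[
|R_n\psi(\xi)-R_n\psi(\xi')|\le\omega(2\eta)+(e^{2|s|\eta}-1)\|\psi\|_\infty .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:conv}
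For every $\psi\in C(K)$, the sequence $R_n\psi$ converges uniformly to a constant $\alpha(\psi)$.
\end{theorem}

\begin{proof}
The identity
\[
R_{n+1}\psi(\xi)=\sum_{a\in A}\frac{J(a,\xi)\,\LL^n1(a\xi)}{\LL^{n+1}1(\xi)}\,R_n\psi(a\xi)
\]
expresses $R_{n+1}\psi(\xi)$ as a convex combination of values of $R_n\psi$. So $\min R_n\psi$ increases and $\max R_n\psi$ decreases, and it remains to show that their difference $\osc R_n\psi$ tends to zero.

Let $\epsilon>0$. By Lemma \ref{lem:nonexp} c), the sets $w_jK$ shrink to $g^+$. By Proposition \ref{pro:equi}, there is therefore a letter $w$ such that $\osc_{wK}R_n\psi\le\epsilon$ for all $n$. By \eqref{eq:bounded}, the coefficient of $w$ in the convex combination is at least some $q>0$ independent of $n$ and $\xi$. Thus
\[
\osc R_{n+1}\psi\le q\epsilon+(1-q)\osc R_n\psi ,
\]
and $\lim_n\osc R_n\psi\le\epsilon$.
\end{proof}

\begin{corollary}\label{cor:unique}
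For each $\chi$ there is exactly one $s$ for which $\Gamma$ has a $(\chi,s)$-conformal measure, and this measure is unique up to a constant factor.
\end{corollary}

\begin{proof}
Since $|\chi(\gamma)|=O(|\gamma|)$, the series $\sum_\gamma e^{\chi(\gamma)-\sigma|\gamma|}$ has a finite abscissa of convergence $s$. Patterson's construction \cite{Pat}, which needs only the continuous extension of $z\mapsto d(\cdot,z)-d(o,z)$ to $\bar X$, then produces a $(\chi,s)$-conformal measure; see also \cite{Cou}.

Since $|v|\ge n$ for $v\in A^n$, the estimate \eqref{eq:bounded} cannot hold for two values of $s$. If $\nu$ is $(\chi,s)$-conformal, then \eqref{eq:eigen} and Theorem \ref{thm:conv} give
\[
\int_\Sigma\psi\,d\nu=\int_\Sigma R_n\psi\cdot\LL^n1\,d\nu\xrightarrow[n\to\infty]{}\alpha(\psi)\,\nu(\Sigma).
\]
So $\nu|_\Sigma$ is determined up to a factor. As $\nu$ is carried by $\bigcup_ng^{-n}\Sigma$, equation \eqref{eq:conf} then determines $\nu$.
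\end{proof}

We let $m_\chi=d\nu(\xi)\,e^{st}dt$, where $s$ and $\nu$ are given by this corollary.

\section{Proof of the classification: Theorems A and B}

We use the fact that a $\Delta$-invariant Radon measure is an integral $m=\int m^\omega\,d\sigma(\omega)$ of ergodic Radon measures \cite{Aa}, together with the following observation.

\begin{lemma}\label{lem:moment}
Let $F$ be a homeomorphism of $\HH$. Suppose that $F_*m=e^cm$, and that $F_*m^\omega=e^{c(\omega)}m^\omega$ for almost every $\omega$. Then $c(\omega)=c$ almost everywhere.
\end{lemma}

\begin{proof}
For non-negative $\psi\in C_c(\HH)$ and $j=0,\pm1$, we have $\int e^{j(c(\omega)-c)}m^\omega(\psi)\,d\sigma=m(\psi)$. Hence $\int\bigl(\cosh(c(\omega)-c)-1\bigr)m^\omega(\psi)\,d\sigma=0$, and the claim follows by letting $\psi$ increase to $1$.
\end{proof}

\begin{proposition}\label{pro:nil}
Let $\Delta$ be normal with $G=\Gamma/\Delta$ nilpotent. Then every ergodic $\Delta$-invariant Radon measure $m$ is a multiple of some $m_\chi$ with $\chi|_\Delta=0$.
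\end{proposition}

\begin{proof}
The subgroup $\Delta$ is non-trivial, since $\Gamma$ is not nilpotent. By Corollary \ref{cor:homog}, $m=d\nu\,e^{st}dt$, and the central elements of $G$ multiply $m$ by constants. We argue by induction on the nilpotency class $c$ of $G$. If $G$ is abelian, then $m$ satisfies \eqref{eq:qi} on $\Gamma$ for some $\chi$ vanishing on $\Delta$, and Corollary \ref{cor:unique} applies.

Let $c\ge2$, and let $z$ belong to the last non-trivial term $G_c$ of the lower central series. Then $m(zZ)=e^\lambda m(Z)$ for some $\lambda$ and all $Z$. Take $Z=\{u:u(o)\in[0,1]\}$. Since $|u(\gamma o)-u(o)|\le|\gamma|$, the product form of $m$ gives $m(\gamma Z)\le e^{|s||\gamma|}m(Z)$ for every $\gamma\in\Gamma$. The word length of $z^j$ in $G$ is $o(|j|)$, so $z^j$ has a representative $\gamma_j\in\Gamma$ with $|\gamma_j|=o(|j|)$. Thus $j\lambda\le o(|j|)$ as $j\to\pm\infty$, and $\lambda=0$. So $m$ is invariant, and ergodic, under the preimage of $G_c$ in $\Gamma$. This lowers the class.
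\end{proof}

\begin{proof}[Proof of Theorem A]
Existence is part of Corollary \ref{cor:unique}. Let $m$ satisfy \eqref{eq:qi} on $\Gamma$, and decompose it into ergodic components for $[\Gamma,\Gamma]$. By Proposition \ref{pro:nil}, $m^\omega$ is a multiple of some $m_{\chi_\omega}$. Lemma \ref{lem:moment}, applied to each $\gamma\in\Gamma$, shows that $\chi_\omega=\chi$ almost everywhere. Hence $m$ is a multiple of $m_\chi$.
\end{proof}

\begin{proof}[Proof of Theorem B]
a) By Corollary \ref{cor:homog}, an ergodic measure has the stated form. Its $\nu$ is extremal, since an invariant measure dominated by an ergodic one is a multiple of it. Conversely, let $\nu$ be extremal and $s$-conformal, and decompose $m=d\nu\,e^{st}dt$ into ergodic components $d\nu^\omega e^{s(\omega)t}dt$. Lemma \ref{lem:moment} with $F=T_1$ gives $s(\omega)=s$ almost everywhere. Then $\nu=\int\nu^\omega d\sigma$ is an integral of $s$-conformal measures. By extremality almost all of them are proportional to $\nu$, so $m$ is ergodic.

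b) One inclusion is Proposition \ref{pro:nil}. If $\chi|_\Delta=0$, decompose $m_\chi$ into ergodic components for $\Delta$. As in the proof of Theorem A, almost all of them are multiples of $m_\chi$. So $m_\chi$ is ergodic.
\end{proof}

\begin{proof}[Proof of Corollary A]
The first statement is Theorem A with $\chi=0$. On an orientable surface, the stable horocycles are the orbits of a continuous flow on $SX$ that commutes with $\Gamma$. The unit tangent vectors of the geodesics through $o$ form a global cross-section, which is homeomorphic to $\HH$. So the invariant probabilities of the horocycle flow on $SM$ correspond to the $\Gamma$-invariant Radon measures on $\HH$, taken up to a factor, and there is exactly one.
\end{proof}

\end{document}
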